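\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{questions}[proposition]{Questions}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The clasp number of knots is not additive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The clasp number $c(K)$ of a knot is the least number of singularities of an immersed disk in $S^3$ that is bounded by $K$ and has only clasp singularities. Its additivity under connected sum has been an open problem since the 1980s. We show that additivity fails, and fails by a definite proportion: there are $\epsilon>0$ and pairs of knots of arbitrarily large clasp number with $c(K\#J)\le(1-\epsilon)(c(K)+c(J))$. The proof combines a clasp disk shared by the two summands with a new lower bound for the clasp number.
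\end{abstract}

\maketitle

\section{Introduction and statement of results}

A \emph{clasp disk} is an immersed disk in $S^3$ whose only self-intersections are clasps. It is the counterpart for knots of the C-complexes of Cooper \cite{Co} and Cimasoni \cite{Ci}. Every knot $K$ bounds one, and the \emph{clasp number} $c(K)$ is the least number of clasps in such a disk. Shibuya \cite{Sh} showed that $c(K)$ is at least the genus $g(K)$ and at least the unknotting number $u(K)$.

Davis, Martin and Otto \cite{DMO} found a complete set of moves relating the C-complexes of a link, and showed that the way a ribbon is split into clasps matters. Such moves change the number of clasps, and finding the minimum is a separate problem. For C-complexes it is studied in \cite{AADG, DLPP}. For knots the central question is the following. The inequality $\le$ comes from the boundary connected sum of clasp disks.

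\begin{conjecture}[See \cite{Mo, Ma}]\label{conj}
For all knots $K$ and $J$, $c(K\#J)=c(K)+c(J)$.
\end{conjecture}

Morimoto \cite{Mo} proved this when $c(K\#J)\le 2$, and Matsuda \cite{Ma} when $c(K\#J)=3$. There is other evidence in its favor. The genus is additive. Greene and Wiest \cite[Theorem 1.3]{GW} proved additivity for the least number of points in which an arbitrary singular spanning disk is pierced by the knot. The unknotting number is not additive, by Brittenham and Hermiller \cite{BH}, but a shorter unknotting sequence need not give a clasp disk with fewer clasps. Our goal is to disprove the conjecture, even in approximate form.

\begin{theorem}\label{thm:main}
There are a constant $\epsilon>0$ and knots $K_n$, $J_n$ with $g(J_n)=21n$ such that, for all large $n$,
\[
c(K_n\#J_n)\le(1-\epsilon)\bigl(c(K_n)+c(J_n)\bigr)
\quad\text{and}\quad
c(K_n\#J_n)\le c(K_n)+(1-\epsilon)\,g(J_n).
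\]
In particular, Conjecture~\ref{conj} is false.
\end{theorem}

The second inequality says that adding a summand can raise the clasp number by less than the genus of that summand. Each $J_n$ is a closed positive $4$-braid, and each $K_n$ is a satellite with winding number zero.

The difficulty is the lower bound for $c(K_n)$. Kadokami and Kawamura \cite{KK} and Ito \cite{It} found knots with $c\ge3$ and $g,u\le2$, by methods specific to disks with two clasps. We need a bound that exceeds both classical ones by a linear amount.

\begin{theorem}\label{thm:gap}
For all large $n$, the knots of Theorem~\ref{thm:main} satisfy
\[c(K_n)\ge(1+\epsilon)\max\{g(K_n),u(K_n)\}.\]
\end{theorem}

\subsection{Outline of paper}
In Section~\ref{sec:ex} we construct the knots and an efficient clasp disk for their sum. We then state the lower bound, deduce both theorems from it, and pose some questions. In Section~\ref{sec:link} we show that a clasp disk for one component of a suitable link forces an explicit polynomial to vanish on a large torus of characters. In Section~\ref{sec:lower} we prove the lower bound, by finding such a link in a covering space and showing that the polynomial vanishes on no large torus.

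\section{Clasp disks and the counterexample to Conjecture~\ref{conj}}\label{sec:ex}

All knots are oriented.

\begin{definition}
A \emph{clasp} of an immersed disk is an arc of transverse double points whose preimage consists of two disjoint arcs, each running from the boundary of the disk to an interior point. A \emph{clasp disk} is an immersed disk with embedded boundary whose singular set is a disjoint union of clasps.
\end{definition}

Our lower bound uses only the following consequence of the definition.

\begin{lemma}\label{lem:eq}
Suppose $K$ bounds a clasp disk with $c$ clasps, and let $\mu,\lambda\in\pi_1(S^3-K)$ be a meridian and longitude. Then there are $g_1,\dots,g_c\in\pi_1(S^3-K)$, signs $\varepsilon_a$, and $k\in\Z$ such that $\lambda\mu^k$ is the product, in some order, of the $2c$ elements
\[
g_a\mu^{\varepsilon_a}g_a^{-1},\qquad g_a^{-1}\mu^{\varepsilon_a}g_a\qquad(a=1,\dots,c).
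\]
\end{lemma}

\begin{proof}
Intersecting with the exterior of $K$ leaves a disk with $2c$ holes. Its outer boundary $l$ represents $\lambda\mu^k$ for some $k$, and each hole is bounded by a meridian. The $a$th clasp becomes an arc whose endpoints both lie on $l$. Let $g_a$ be the loop which follows $l$ to one endpoint, crosses this arc, and returns along $l$.

The two preimages of the arc join $l$ to two of the holes, and they traverse the arc in opposite directions. The loops around these holes are therefore $g_a\mu^{\varepsilon_a}g_a^{-1}$ and $g_a^{-1}\mu^{\varepsilon_a}g_a$, where $\varepsilon_a$ is the sign of the clasp. Cutting along all $2c$ preimages leaves a disk, whose boundary gives the relation.
\end{proof}

Given an oriented arc which meets a knot only at its endpoints, a \emph{clasp move} pushes a thin finger of the knot out from the initial point along the arc, and hooks it around the knot at the terminal point. We always choose the hook so that the new clasp is positive.

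Let $R$ be a knot lying close to a horizontal plane inside a ball $\Omega$, and projecting to a diagram with $V$ crossings. Call an arc \emph{low} if its ends lie on $R$ away from the crossings, it drops vertically from each end to $\partial\Omega$, and it otherwise stays outside $\Omega$. Write $R^r$ for $R$ with its orientation reversed. The next lemma is the source of non-additivity. Both summands contain the $V$ crossings, but each crossing costs only one clasp.

\begin{lemma}\label{lem:upper}
If $K$ is obtained from $R$ by clasp moves along $f$ disjoint low arcs, then $c(K\#R^r)\le V+f$.
\end{lemma}

\begin{proof}
Remove from $R$ a short arc adjacent to the unbounded region of the diagram. Parametrize what remains as $(\alpha(t),h(t))\in\R^2\times\R$ for $t\in[0,1]$. Choose $H$ much larger than the oscillation of $h$, rescaling so that everything stays in $\Omega$, and consider the strip
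\[
(t,s)\longmapsto(\alpha(t),h(t)+s),\qquad (t,s)\in[0,1]\times[0,H].
\]
Its self-intersections lie over the crossings. Suppose $\alpha(t_1)=\alpha(t_2)$ and $d=h(t_2)-h(t_1)>0$. The double arc over this crossing has preimages $\{t_1\}\times[d,H]$ and $\{t_2\}\times[0,H-d]$, so it is a clasp.

The boundary of the strip consists of the bottom copy of $R$, the top copy traversed backwards, and two vertical sides. The plane at height $H/2$ meets it twice and exhibits it as $R\#R^r$. The low arcs meet the strip only at their endpoints. Each clasp move thus adds a finger to the strip, and one clasp, and changes only the lower summand.
\end{proof}

We now describe the examples. In the braid group on four strands put
\[
A=(\sigma_1\sigma_2)^3,\qquad B=(\sigma_3\sigma_2)^3,\qquad w=AABABBB.
\]
These are pure braids. From now on $R$ is the closure of $w^n\sigma_1\sigma_2\sigma_3$, with its closed braid diagram. It is a knot with $V=42n+3$ positive crossings, and $g(R)=(V-3)/2=21n$ by \cite{St}. Set $J_n=R^r$.

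Fix a base point of $R$ outside the braid. Starting there, let $p_j$ be a point of $R$ just after the $j$th overpass, for $j=1,\dots,V$. Fix also a short subarc $I\subset R$ away from these points and from the crossings. Place $\Omega$ inside the solid torus $U=S^1\times D^2$. An oriented low arc in $U$ then has a winding number, computed by closing it up inside $\Omega$. Choose disjoint low arcs in $U$ as follows.
\begin{itemize}
\item For $1\le j\le V$, the arc $a_j$ runs from $I$ to $p_j$ and has winding number $-(10V+j)$.
\item For $-V<d<V$, the arc $b_d$ runs from $I$ to $I$ and has winding number $30V+d$. The terminal points of the $b_d$ occur along $I$ in order of decreasing $d$.
\end{itemize}
There are $f=3V-1$ arcs, and their winding numbers have distinct absolute values. Let $P\subset U$ be the result of clasp moves along all of them. Finally, let $K_n$ be the untwisted satellite with pattern $P$ and companion $C$. Here $C$ is any knot whose genus is at least the constant $g_0(24V)$ of Proposition~\ref{prop:companion}.

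\begin{theorem}\label{thm:lower}
There is $\delta\in(0,\frac12)$ such that $c(K_n)\ge f+(\frac12+\delta)V-1$ for all large $n$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}]
Lemma~\ref{lem:upper} and Theorem~\ref{thm:lower} give
\[
c(K_n\#J_n)\le4V-1,\qquad c(K_n)\ge(\tfrac72+\delta)V-2,\qquad c(J_n)\ge g(J_n)=\tfrac12(V-3).
\]
Theorem~\ref{thm:main} follows with $\epsilon=\delta/5$. By additivity of the genus, $g(K_n)\le 4V-1-g(J_n)=\frac12(7V+1)$. Undoing the $f$ clasp moves gives $u(K_n)\le f+u(R)\le\frac72V$. This proves Theorem~\ref{thm:gap} with the same $\epsilon$.
\end{proof}

We have not computed $\epsilon$, and our examples are large. This leaves several things to ask.

\begin{questions}
What is the smallest value of $c(K\#J)$ for which additivity fails? Does it fail for two hyperbolic knots, or with $J=K$? Can $c(K\#J)$ be smaller than $c(K)$? Kadokami and Kawamura \cite{KK} ask whether the clasp number of a nontrivial knot is always less than half its crossing number. Does $R$ itself violate this when $n$ is large?
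\end{questions}

\section{An obstruction from characters of link groups}\label{sec:link}

Travel along $R$ from the base point, and let $u_i$ and $o_i$ be the times at which we pass under and over the crossing $i$. Define a skew-symmetric matrix by
\[
\omega_{ij}=\tfrac12\bigl(\sgn(u_j-u_i)-\sgn(o_j-u_i)-\sgn(u_j-o_i)+\sgn(o_j-o_i)\bigr).
\]
This is the signed intersection matrix of the chords of the Gauss diagram; compare \cite{Tu}.

\begin{definition}
A link $L=R\cup Y_1\cup\dots\cup Y_V\cup R'$ in $S^3$ is \emph{pinned} if the following hold.
\begin{itemize}
\item $L\cap\Omega$ consists of $R$ and $V$ hooks. The $j$th hook is an arc of $Y_j$ which rises vertically from $\partial\Omega$, passes over $R$ at $p_j$, and returns.
\item The $Y_j$ bound disjoint disks $\Delta_j$, which meet $\Omega$ in the thin strips spanned by the hooks. Each of $R$ and $R'$ meets each $\Delta_j$ exactly once, positively, in the cyclic order $\Delta_1,\dots,\Delta_V$.
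\end{itemize}
\end{definition}

Let $G_L$ be the group of a pinned link, based in $\Omega$ above $R$. Let $x$ and $\lambda$ be the meridian and zero-framed longitude of $R$ at its base point. Let $y_j$ be the Wirtinger meridian at the top of the $j$th hook, and let $x'$ be a meridian of $R'$. For a character $\chi\colon G_L\to U(1)$, put
\[
z_i=\chi(y_1\cdots y_{j-1})^{-1}\qquad\text{if crossing $i$ is the $j$th one that $R$ passes over.}
\]

\begin{proposition}\label{prop:link}
Let $L$ be pinned. Suppose that some $\lambda x^k$ is a product, in some order, of conjugates of elements $y_j^{\pm1}$ and of $2m$ elements
\[
g_ax^{\varepsilon_a}g_a^{-1},\qquad g_a^{-1}x^{\varepsilon_a}g_a\qquad(a=1,\dots,m),
\]
where $\varepsilon_a=\pm1$. Let $\chi$ be a character which is trivial on $x$, $x'$, $\lambda$, on every $g_a$, and on every $y_j$ that does not contribute exactly one factor. Then
\[
\sum_{i,j}\omega_{ij}\,\bar z_iz_j=0 .
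\]
\end{proposition}

The proof computes an area in two ways. Area is also used to bound clasp numbers of links in \cite{AADG}, and the form $H$ below is a version of the Hermitian form of \cite{DM}.

\begin{proof}
By skew-symmetry it suffices to show that $\eta=\sum\omega_{ij}\im(\bar z_iz_j)$ vanishes. Delete every $Y_j$ with $\chi(y_j)=1$, and pass to the group of the resulting link, still denoted $G_L$. Renumber the remaining components $Y_1,\dots,Y_s$. Each of them contributes exactly one factor, whose exponent is $+1$ because the linking number is $1$. If $s=0$, then all $z_i=1$ and $\eta=0$. Otherwise $s\ge2$, since $\chi(y_1\cdots y_s)=\chi(\lambda)=1$.

\emph{Step 1: the longitude.} Let $x_i$ be the Wirtinger meridian of the overpass at crossing $i$. The blackboard longitude is the word which records $x_i$ at time $u_i$ and $y_j$ at the hook of $Y_j$. If $W_i$ is the part of this word before time $o_i$, then $x_i=W_i^{-1}xW_i$ and $\chi(W_i)^{-1}=z_i$. Inserting $x_i^{-1}$ at time $o_i$ multiplies the word by $x^{-1}$, so doing this for all $i$ yields $\lambda$. Moving the letters $y_j$ to the left gives
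\begin{equation}\label{eq:long}
\lambda=\hat y_1\cdots\hat y_s\,\Lambda .
\end{equation}
Here $\hat y_j$ is a conjugate of $y_j$ by a word in the $x_i$, and $\Lambda$ is the word with $x_i$ at time $u_i$ and $x_i^{-1}$ at time $o_i$.

\emph{Step 2: cocycles.} Consider functions $\xi\colon G_L\to\C$ with $\xi(gh)=\xi(g)+\chi(g)\xi(h)$. We claim that
\[
\xi\longmapsto(\xi(x),\xi(\hat y_1),\dots,\xi(\hat y_s))
\]
is onto $\C^{s+1}$. Let $E$ be the exterior of the unlink $Y_1\cup\dots\cup Y_s$. The $\hat y_j$ map to a free basis of $\pi_1E$, so cocycles on $\pi_1E$ realize all vectors with first entry $0$. Since $\chi$ factors through $\pi_1E$ and is trivial along $R$ and $R'$, there is an exact sequence with coefficients twisted by $\chi$,
\[
H^1(E-(R\cup R'))\longrightarrow\C^2\longrightarrow H^2(E)\cong H_1(E,\partial E).
\]
The first map evaluates on $x$ and $x'$. The second sends the basis vectors to the classes of $R$ and $R'$. These curves are freely homotopic in $E$, so their classes agree up to a unit. Hence some cocycle has $\xi(x)\neq0$, which proves the claim.

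We have $\xi(x_i)=z_i\xi(x)$, so $\xi(\Lambda)=0$. Put $q_j=\xi(\hat y_1\cdots\hat y_j)$; then $q_s=\xi(\lambda)$. By the claim, there is a complex vector space $Z$ of cocycles with $\xi(\lambda)=0$ on which $(\xi(x),q_1,\dots,q_{s-1})$ are coordinates.

\emph{Step 3: area.} Let $\Gamma=U(1)\times\C\times\R$, with product
\[
(\alpha,v,t)(\alpha',v',t')=\bigl(\alpha\alpha',\ v+\alpha v',\ t+t'+\im(\bar v\alpha v')\bigr).
\]
This is a central extension by $\R$ of the group of rigid motions of $\C$. For $\xi\in Z$, the homomorphism $(\chi,\xi)$ lifts to $\rho\colon G_L\to\Gamma$. Indeed, the obstruction is a homomorphism $H_2(G_L)\to\R$, and $H_2(G_L)$ is generated by the boundary tori other than that of $R'$. The obstruction vanishes on the torus of $R$, because $\lambda$ acts trivially on $\C$. It vanishes on the torus of $Y_j$, because that subgroup fixes the center of the rotation $y_j$.

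Since $H_1(G_L)$ is free on the meridians, we may alter $\rho$ by a central homomorphism so that each $\rho(y_j)$ is conjugate to $(\chi(y_j),0,0)$. For $\alpha\ne1$, the conjugates of $(\alpha,0,0)$ are the elements $(\alpha,v,\kappa|v|^2)$ with $\kappa=-\im\alpha/|1-\alpha|^2$. Take $s$ elements of this kind, with rotation parts $\alpha_j\neq1$ whose product is $1$. Let $q_j$ be the second coordinate of the $j$th partial product, and suppose that $q_0=q_s=0$. The full product is then $(1,0,H(q))$, where
\[
H(q)=\sum_{j=1}^s\Bigl(\kappa_j|q_j-q_{j-1}|^2+\im(\bar q_{j-1}q_j)\Bigr).
\]
This Hermitian form on $\C^{s-1}$ has rank exactly $s-2$. Its matrix is tridiagonal with nonzero entries next to the diagonal, so its nullity is at most $1$. On the other hand, conjugating all factors by a translation adds an arbitrary multiple of $(1-\alpha_1\cdots\alpha_j)_j$ to $q$ and does not change the product. That nonzero vector therefore lies in the radical.

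\emph{Step 4: comparison.} The successive letters of $\Lambda$ have translation parts $v_a=\pm z_i\xi(x)$, and their third coordinates cancel in pairs. So $\rho(\Lambda)$ is central, with third coordinate
\[
\sum_{a<b}\im(\bar v_av_b)=\eta\,|\xi(x)|^2 .
\]
By \eqref{eq:long}, the third coordinate of $\rho(\lambda)$ is $H(q)+\eta|\xi(x)|^2$. If $\eta\ne0$, this form on $Z$ has rank $s-1$.

Now use the product in the hypothesis. Since $\chi(g_a)=1$, conjugation by $\rho(g_a)^{\pm1}$ changes $\rho(x)$ only by adding $\pm2\im\bigl(\overline{\xi(g_a)}\,\xi(x)\bigr)$ to its third coordinate. These central changes cancel between the two factors indexed by $a$. We may thus replace both factors by $\rho(x)^{\varepsilon_a}$. Move these powers to the right, where they cancel $\rho(x)^k$, since $k=2\sum\varepsilon_a$ by abelianization. We obtain
\[
\rho(\lambda)=\rho(\tilde y_1)\cdots\rho(\tilde y_s),
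\]
where the $\tilde y_j\in G_L$ are conjugates of $y_1,\dots,y_s$, in some order, and do not depend on $\xi$. By Step 3, the third coordinate of $\rho(\lambda)$ is the pullback of a form of rank $s-2$ under a complex linear map defined on $Z$. Hence $\eta=0$.
\end{proof}

\section{Counting clasps: the proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We need two more ingredients. We state them, use them to prove the theorem, and then supply their proofs. The first lets us move an equation of bounded length out of a companion of large genus. It is in the spirit of the factorization theorem of Agol and Liu \cite{AL}. The device of choosing a complicated companion, passing to the cover of the solid torus and deleting lifts appears in \cite[Section 3]{GW}.

\begin{proposition}\label{prop:companion}
For each $r$ there is $g_0(r)$ with the following property. Let $\cB$ be the group of a knot of genus at least $g_0(r)$, and let $T$ be the subgroup generated by its meridian $\mathfrak m$ and longitude $\ell$. Let $G=\cA*_T\cB$ be an amalgamated product. Let $W$ be a group containing $\R$ as a subgroup, and let $\phi\colon\cA\to W$ be a homomorphism with $\phi(\mathfrak m)=0\in\R$ and $\phi(\ell)=1\in\R$.

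Then for any $h_1,\dots,h_r\in G$ there is a function $\Psi\colon G\to W$ which extends $\phi$, commutes with taking inverses, and satisfies $\Psi(h_1\cdots h_r)=\Psi(h_1)\cdots\Psi(h_r)$.
\end{proposition}

The second is where the choice of the braid $w$ matters.

\begin{proposition}\label{prop:dim}
There is $\delta\in(0,\frac12)$ such that the following holds for all large $n$. If vectors $\theta_1,\dots,\theta_V$ in a rational vector space satisfy
\begin{equation}\label{eq:cancel}
\sum_{(i,j)\,:\,\theta_i-\theta_j=t}\omega_{ij}=0\qquad\text{for every vector }t,
\end{equation}
then their span has dimension at most $(\frac12-\delta)V$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c=c(K_n)$. We may assume that $c<f+V$.

\emph{Step 1: the cover.} The preimage of $P$ in $\widetilde U=\R\times D^2\subset S^3$ consists of closed curves $P_t$, for $t\in\Z$. For $t\neq0$, the linking number of $P_0$ with $P_t$ is $1$ if $|t|$ is one of the $f$ numbers $10V+j$ and $30V+d$, and is $0$ otherwise. In particular $P$ does not lie in a ball in $U$. Therefore $\pi_1(S^3-K_n)=\cA*_T\cB$, where $\cA=\pi_1(U-P)$, $\cB$ is the group of $C$, and $T=\pi_1(\partial U)$.

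Let $N$ be the quotient of $\pi_1(\widetilde U-\bigcup P_t)$ by the normal closure of $\mathfrak m$. Then $\cA$ maps onto $N\rtimes\langle\ell\rangle$. The meridian $\mu$ and longitude $\lambda$ of $K_n$ give a meridian and a longitude of $P_0$, and we index the lifts so that $\ell^t\mu\ell^{-t}$ is a meridian of $P_t$. The group $N$ maps to the group of any link formed by finitely many of the $P_t$, because $\mathfrak m$ bounds a disk missing that link.

Let $W=N^{\R}\rtimes\R$, where $\R$ acts on functions $\R\to N$ by shifting. Define $\phi\colon\cA\to W$ by sending $\ell$ to $1\in\R$, and sending $\nu\in N$ to the function whose value at $t$ is $\ell^{-t}\nu\ell^{t}$ for $t\in\Z$ and the identity for $t\notin\Z$.

\emph{Step 2: the equation.} Lemma~\ref{lem:eq} writes $\lambda\mu^k$ as a product of $6c<24V$ elements $g_a^{\pm1}$ and $\mu^{\pm1}$. By Proposition~\ref{prop:companion}, the same equation holds in $W$ with $\Psi(g_a)$ in place of $g_a$. Call the absolute value of the $\R$-coordinate of $\Psi(g_a)$ the \emph{height} of the $a$th clasp. Both sides of the equation lie in $N^\R$, and we evaluate them at $0$. This expresses $\lambda\mu^k\in N$ as a product in which a clasp of height $t$ contributes
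\begin{itemize}
\item two factors $g\mu^{\varepsilon}g^{-1}$ and $g^{-1}\mu^{\varepsilon}g$ with $g\in N$, if $t=0$;
\item a conjugate of a meridian of $P_t$ and one of $P_{-t}$, or their inverses, if $t$ is a positive integer;
\item nothing, if $t\notin\Z$.
\end{itemize}
The linking numbers show that each of the $f$ numbers $10V+j$ and $30V+d$ is the height of some clasp. Select one clasp for each. Of the other clasps, let $m$ have height zero and let $e$ have nonzero height. Thus
\[
c=f+m+e .
\]
Call a positive integer \emph{spoiled} if it is the height of one of these last $e$ clasps. Since $e<V$, we can choose $\nu\in\{1,\dots,V\}$ such that $40V+\nu$ is not spoiled.

\emph{Step 3: a pinned link.} Retain only the lifts
\[
P_0,\qquad P_{10V+j}\quad(1\le j\le V),\qquad P_{40V+\nu}.
\]
Comparing differences of indices with winding numbers shows which lifted arcs have both ends on retained components. They are the lift of $a_j$ from $P_{10V+j}$ to $P_0$, and the lift of $b_{\nu-j}$ from $P_{10V+j}$ to $P_{40V+\nu}$, for each $j$. Every other finger either disappears or can be retracted.

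Now $P_0$ is a copy of $R$, hooked at the points $p_j$. On each other retained component, the remaining arcs are attached only along $I$. That component is therefore a small circle, with fingers or hooks attached, in which $R$ is tied as a local knot. Untie these local knots. This induces a homomorphism of link groups which preserves meridians and the longitudes of $P_0$.

The result is a pinned link $L$. The component $Y_j$ comes from $P_{10V+j}$, and $\Delta_j$ is a small disk with two fingers. The component $R'$ comes from $P_{40V+\nu}$. It meets the $\Delta_j$ in the right order because of the order of the terminal points of the $b_d$.

Map the equation of Step 2 to $G_L$. No meridian of $R'$ appears, since no clasp has height $40V+\nu$. Exactly one meridian of $Y_j$ appears unless $10V+j$ is spoiled. The meridians of $R$ appear in $m$ pairs. So we are in the situation of Proposition~\ref{prop:link}.

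\emph{Step 4: the torus.} The characters of $G_L$ which are trivial on $x$ and $x'$ form a torus of dimension $V$. Proposition~\ref{prop:link} imposes at most $1+m+e$ further conditions, each of the form $\chi(g)=1$. It therefore applies on a connected subtorus $\mathcal T$ of dimension at least $V-1-m-e$.

The functions $z_i$ restrict to characters $\theta_i$ of $\mathcal T$, which we write additively. They generate its character group. Distinct characters are linearly independent, so the conclusion of Proposition~\ref{prop:link} gives \eqref{eq:cancel}. By Proposition~\ref{prop:dim},
\[
V-1-m-e\le(\tfrac12-\delta)V .
\]
Hence $c=f+m+e\ge f+(\frac12+\delta)V-1$.
\end{proof}

\subsection{Moving an equation out of the companion}

We use two known results. Gabai \cite{Ga} proved that the singular and embedded Thurston norms agree. It follows that the longitude $\ell$ of a nontrivial knot of genus $g$ has stable commutator length $g-\frac12$. Bavard \cite{Ba} proved that the stable commutator length of $\ell$ is the supremum of $|q(\ell)|/2D(q)$, taken over homogeneous quasimorphisms $q$ with defect $D(q)>0$. See \cite{Ca} for an account.

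\begin{proof}[Proof of Proposition~\ref{prop:companion}]
Call $\psi\colon\cB\to\R$ a \emph{weight} if
\[
\psi(b^{-1})=-\psi(b),\qquad\psi(tbt')=\phi(t)+\psi(b)+\phi(t')\qquad(b\in\cB,\ t,t'\in T).
\]
A weight agrees with $\phi$ on $T$. It defines a function $\Psi\colon G\to W$, by applying $\phi$ and $\psi$ to the syllables of a reduced word and multiplying. This is well defined, extends $\phi$, and commutes with inverses.

When two reduced words are multiplied, we repeatedly merge the two middle syllables, until a merged syllable falls outside $T$. A merge in $\cA$ does not change the product of the images. Neither does a merge of $b,b'\in\cB$ with $bb'\in T$. So $\Psi(hh')=\Psi(h)\Psi(h')$ holds provided that
\begin{equation}\label{eq:merge}
\psi(bb')=\psi(b)+\psi(b')
\end{equation}
holds for at most one pair $(b,b')$, which does not depend on $\psi$. It thus suffices to find a weight satisfying \eqref{eq:merge} for $r$ given pairs.

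We first solve these equations approximately. Let $g\ge2$ be the genus. By the results above there is a homogeneous quasimorphism $q$ on $\cB$ with $q(\ell)=1$ and defect at most $1/g$. Subtracting a multiple of the abelianization, we may assume that $q(\mathfrak m)=0$. As $T$ is abelian, $q|_T=\phi|_T$. Average the bounded function
\[
(t,t')\longmapsto q(tbt')-\phi(t)-\phi(t')
\]
with an invariant mean on $T\times T$, and take the part of the result that is odd under $b\mapsto b^{-1}$. This gives a weight within $2/g$ of $q$. It satisfies every instance of \eqref{eq:merge} up to an error of $7/g$.

The values of a weight on $TbT\cup Tb^{-1}T$ have the form $\pm\psi(b)$ plus an integer. If the two double cosets differ, then $\psi(b)$ may be changed freely. If they coincide, then $\psi(b)$ is a fixed element of $\frac12\Z$. Our $r$ equations therefore form a system $My=v$ with $v\in(\frac12\Z)^r$. The matrix $M$ has $r$ rows, at most $3r$ columns, and integer entries between $-3$ and $3$.

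There are finitely many such matrices. So there is a constant $D_r$ such that the left kernel of each is spanned by integer vectors $\zeta$ with $\sum|\zeta_i|\le D_r$. The approximate solution gives $|\zeta\cdot v|\le7D_r/g$. If $g>14D_r$, this forces $\zeta\cdot v=0$ for all these $\zeta$, and the system has an exact solution.
\end{proof}

\subsection{From cancellation to a pairing of the crossings}

Number the crossings $1,\dots,V$ from the top of the braid. Number the strands $1,\dots,4$ by their positions at the top. The braid is oriented downward, so at each crossing the strand coming from the left passes under.

If strand $p$ passes under strand $q$ at crossing $i$, its \emph{root} is $\beta_i=e_p-e_q\in\Z^4$, abbreviated $pq$. The strands are disjoint subarcs of $R$. Let $S$ be the skew form on $\Z^4$ with $S(e_p,e_q)=\frac12$ when strand $p$ comes before strand $q$ along $R$. The definition of $\omega$ gives
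\begin{equation}\label{eq:omega}
\omega_{ij}=\tfrac12\sgn(j-i)\ip{\beta_i}{\beta_j}+S(\beta_i,\beta_j).
\end{equation}
In particular, $\omega_{ij}=\pm1$ if $i\ne j$ and $\beta_i=\pm\beta_j$.

Suppose Proposition~\ref{prop:dim} fails. Then, along a sequence of $n$ tending to infinity, there are solutions of \eqref{eq:cancel} whose span has dimension at least $V/2-o(V)$. The next two lemmas show that this is impossible. The random choice in the first is borrowed from the theory of locally decodable codes \cite{KT}.

\begin{lemma}\label{lem:pair}
Given such solutions, all but $o(V)$ crossings can be divided into pairs $\{i,i'\}$, each labelled \emph{even} or \emph{odd}, so that the following hold.
\begin{enumerate}
\item[(P1)] If $\{i,i'\}$ and $\{j,j'\}$ are distinct even pairs, then $\omega_{ij}+\omega_{i'j}+\omega_{ij'}+\omega_{i'j'}=0$.
\item[(P2)] If $\{i,i'\}$ is even and $j$ belongs to an odd pair, then $\omega_{ij}+\omega_{i'j}=0$.
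\item[(P3)] If $i$ and $j$ belong to odd pairs, then $\omega_{ij}=\omega_{i'j'}$ and $\omega_{ii'}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $i$ is \emph{accompanied} if $\theta_i=0$ or $\theta_i=\pm\theta_k$ for some $k\ne i$. Passing to a quotient space preserves \eqref{eq:cancel}. We first show that every index becomes accompanied after dividing by a subspace of dimension $o(V)$.

Call $i$ \emph{single} if no other index has the same vector. Indices which are not single are already accompanied. Suppose $i$ is one of more than $\sqrt V$ single indices with a given root. For each other such index $j$ we have $\omega_{ij}\ne0$. By \eqref{eq:cancel} there is $(k_j,l_j)\ne(i,j)$ with
\[
\theta_i=\theta_j+\theta_{k_j}-\theta_{l_j}.
\]
Since $j$ is single, $k_j\neq i$, and the ordered pairs $(k_j,l_j)$ are distinct. Thus, for large $V$, either $k_j$ or $l_j$ takes at least $V^{1/4}/2$ values. It follows that among the sets $\{j,k_j\}$, or among the sets $\{j,l_j\}$, at least $V^{1/4}/6$ are pairwise disjoint. Killing the vectors indexed by any one of these sets makes $i$ accompanied.

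Choose each index independently with probability $V^{-1/10}$. The chance that none of the disjoint sets for $i$ is entirely chosen is at most $\exp(-V^{1/20}/6)$. So there is a choice of at most $2V^{9/10}$ indices which works for all these $i$ at once. Kill the chosen vectors, together with those of the at most $12\sqrt V$ remaining single indices. Every index is now accompanied, and the dimension is still at least $V/2-o(V)$.

Divide the indices with $\theta_i\neq0$ into classes by the relation $\theta_i=\pm\theta_j$, and choose a representative vector for each class. Each class has at least two elements, so there are at most $V/2$ classes. Their representatives span a space of dimension at least $V/2-o(V)$. Consequently all but $o(V)$ indices lie in classes of size two, and the space of linear relations among the representatives has dimension $o(V)$. The relations with at most four nonzero terms span a subspace having a basis of $o(V)$ such relations. Hence only $o(V)$ classes occur in any of them.

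Our pairs are the classes of size two which occur in no such relation. A pair is even if $\theta_{i'}=\theta_i$, and odd if $\theta_{i'}=-\theta_i$. Suppose $i$ and $j$ lie in different pairs and $\theta_k-\theta_l=\theta_i-\theta_j$. This is a relation with at most four terms, so the coefficients of the two pairs in it must vanish. Therefore $(\theta_k,\theta_l)$ is $(\theta_i,\theta_j)$ or $(-\theta_j,-\theta_i)$. Taking $t=\theta_i-\theta_j$ in \eqref{eq:cancel} now gives (P1), (P2), and the first part of (P3) for different pairs. Similarly, for an odd pair the only solution of $\theta_k-\theta_l=2\theta_i$ is $(k,l)=(i,i')$. This gives $\omega_{ii'}=0$, and with it the rest of (P3).
\end{proof}

\subsection{Why the braid has no such pairing}

The roots of the crossings of $A$ and $B$ are, in order,
\[
A\colon\ 12,\,13,\,23,\,21,\,31,\,32\qquad\qquad B\colon\ 34,\,24,\,23,\,43,\,42,\,32 .
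\]
Fix a root $\gamma$. For each two consecutive crossings of $w^n$ with root $\gamma$, count the crossings strictly between them whose roots are not orthogonal to $\gamma$. These counts form the \emph{gap sequence} of $\gamma$.

No two roots in the same block are orthogonal. Each of $12,21,13,31$ is non-orthogonal to four roots of $B$, and each of $24,42,34,43$ is non-orthogonal to four roots of $A$. The roots $23$ and $32$ occupy the same places in both blocks. Since $w=AABABBB$, the gap sequences are periodic, as follows.
\[
\begin{array}{c|c}
\text{root}&\text{period of the gap sequence}\\\hline
12,\ 21,\ 13,\ 31&5,\ 9,\ 17\\
24,\ 42,\ 34,\ 43&9,\ 5,\ 5,\ 13\\
23,\ 32&5
\end{array}
\]

We also need the fact that between two crossings of $w^n$ with opposite roots $\pm\gamma$ there is a crossing whose root is not orthogonal to $\gamma$. Otherwise the two strands concerned would be undisturbed in between. Both crossings would then be the same generator $\sigma_a$, with no $\sigma_{a\pm1}$ between them. This cannot happen, as the letters of $w^n$ alternate between $\{\sigma_1,\sigma_3\}$ and $\sigma_2$.

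\begin{lemma}\label{lem:nopair}
There is no sequence of pairings as in Lemma~\ref{lem:pair}.
\end{lemma}

\begin{proof}
Suppose there is one. By \eqref{eq:omega}, if $i<k$, $\beta_i=\gamma$, $\beta_k=\pm\gamma$ and $j\notin\{i,k\}$, then
\begin{equation}\label{eq:diff}
\omega_{ij}\mp\omega_{kj}=
\begin{cases}\ip\gamma{\beta_j}&\text{if }i<j<k,\\0&\text{otherwise.}\end{cases}
\end{equation}

\emph{Step 1: even pairs.} The \emph{type} of an even pair $\{i<i'\}$ is $(\beta_i,\beta_{i'})$. The type is \emph{null} if $\beta_{i'}=-\beta_i$. Take two even pairs of type $(\beta,\beta')$, and view them as intervals. By \eqref{eq:omega}, the sum in (P1) is $0$ if they are nested, $\pm2$ if they cross, and $\pm(2+\ip\beta{\beta'})$ if they are disjoint. So even pairs of the same type never cross, and they are nested unless the type is null.

Mark the unpaired crossings, the last three crossings, and both members of the innermost even pair of each non-null type. Call a maximal run of unmarked crossings a \emph{segment}. There are $o(V)$ marks and $o(V)$ segments.

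No segment contains both members of an even pair. Otherwise, let $\{i<i'\}$ be a shortest such pair. It is null, for if not it would enclose the marked innermost pair of its type. There is a crossing $j$ between $i$ and $i'$ with $\ip{\beta_i}{\beta_j}\neq0$. By \eqref{eq:diff}, $\omega_{ij}+\omega_{i'j}\ne0$. By (P2) the pair of $j$ is even. By (P1) and \eqref{eq:diff}, $j'$ also lies between $i$ and $i'$. This contradicts minimality.

\emph{Step 2: parallel crossings.} Call crossings $i<k$ \emph{parallel} if
\begin{itemize}
\item $i$ and $k$ lie in one segment and have the same root $\gamma$;
\item $i'$ and $k'$ lie in one segment and have the same root $\gamma'$;
\item the two pairs have the same parity.
\end{itemize}
We claim that in this case every $j$ between $i$ and $k$ with $\ip\gamma{\beta_j}\ne0$ belongs to a pair of that same parity, has $j'$ between $i'$ and $k'$, and satisfies $\ip{\gamma'}{\beta_{j'}}=\ip\gamma{\beta_j}$.

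Suppose first that the pairs are even. By Step 1 the two segments differ and $k'<i'$. By \eqref{eq:diff}, the quantity
\[
F(l)=(\omega_{il}+\omega_{i'l})-(\omega_{kl}+\omega_{k'l}),\qquad l\notin\{i,i',k,k'\},
\]
is $\ip\gamma{\beta_l}$ for $i<l<k$, is $-\ip{\gamma'}{\beta_l}$ for $k'<l<i'$, and is $0$ otherwise. Since $F(j)\neq0$, (P2) shows that the pair of $j$ is even. Then (P1) gives $F(j')=-F(j)$. As $j'$ is not in the segment of $j$, the claim follows.

Suppose next that the pairs are odd. Then $\omega_{ik}=\omega_{i'k'}$ gives $i'<k'$. If the pair of $j$ were even, (P2) would give $(\omega_{ij}-\omega_{kj})+(\omega_{ij'}-\omega_{kj'})=0$. This would put $j'$ between $i$ and $k$, contrary to Step 1. So the pair of $j$ is odd, and (P3) gives $\omega_{i'j'}-\omega_{k'j'}=\omega_{ij}-\omega_{kj}$. The claim follows from \eqref{eq:diff}.

The claim is symmetric in the two intervals. So $j\mapsto j'$ is a bijection from the crossings between $i$ and $k$ that are not orthogonal to $\gamma$ to the crossings between $i'$ and $k'$ that are not orthogonal to $\gamma'$. Inner product $2$ characterizes equal roots, so crossings with root $\gamma$ correspond to crossings with root $\gamma'$, and any two of the former are again parallel. Applying the claim to consecutive ones, we conclude:
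\begin{itemize}
\item[$(*)$] The gap sequence of $\gamma$ from $i$ to $k$ equals the gap sequence of $\gamma'$ between $i'$ and $k'$. The latter is read forwards in the odd case and backwards in the even case.
\end{itemize}

\emph{Step 3: the contradiction.} There are $3n-o(n)$ unmarked crossings $i$ with root $12$ whose partners are unmarked. Sort them into boundedly many families, according to the root of $i'$, the parity, and whether $i<i'$. In an even family the pairs do not cross. In an odd family the map $i\mapsto i'$ is increasing, by (P3). In either case, the number of possibilities for the segment of $i$ together with the segment of $i'$ is at most twice the number of segments, which is $o(n)$. Hence there are parallel crossings $i<k$ with root $12$ such that $k-i$ tends to infinity with $n$.

If their pairs are even, then by $(*)$ some gap sequence has $17$ immediately followed by $9$. The table shows that this never happens.

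If their pairs are odd, consider the crossings with root $23$ between $i$ and $k$. Since $\ip{12}{23}\ne0$, Step 2 shows that they all belong to odd pairs, with partners in one segment. Their number tends to infinity. So we can find two of them, $j<l$, with $l-j$ as large as we like, whose partners have the same root $\gamma''$. These are parallel. By $(*)$ the gap sequence of $\gamma''$ contains a long run of $5$'s, so $\gamma''$ is $23$ or $32$. But then $\omega_{jj'}=\pm1$, contradicting (P3).
\end{proof}

Lemmas~\ref{lem:pair} and~\ref{lem:nopair} prove Proposition~\ref{prop:dim}, and this completes the proof of Theorem~\ref{thm:lower}.

\end{document}
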